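\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ve}{\varepsilon}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\ms}[1]{{\mathsf #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\bT}{\boldsymbol\Theta}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Energy diffusion in an anharmonic crystal]{Energy Diffusion in an Anharmonic Crystal with Momentum Conserving Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an unpinned lattice of anharmonic oscillators in dimension $d\ge3$, with a noise that acts only on the velocities and conserves energy and momentum. For a small but fixed anharmonicity, we prove that the Green-Kubo formula converges and that the equilibrium energy correlations follow the heat equation with this conductivity.
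\end{abstract}
\maketitle

\section{Introduction}

A three dimensional insulating crystal conserves momentum, transmits sound, and is expected to obey Fourier's law. For the usual deterministic lattices of anharmonic oscillators it is not even known that the Green-Kubo formula defines a conductivity (cf.\ \cite{blr}). Basile, Bernardin and Olla \cite{bbo} added to the Hamiltonian dynamics a local random exchange of velocities that respects its conservation laws, so that the model keeps the hydrodynamic modes of the crystal.

With harmonic springs the second moments obey closed equations, and the model is well understood. Without pinning, the conductivity is finite exactly when $d\ge3$ \cite{bbo}. In that case Basile and Olla \cite{bo} proved that the energy correlations follow the heat equation. In $d=1$ they follow a fractional heat equation \cite{jko}.

Much less is known for anharmonic springs. For $d\ge3$, the finite size Green-Kubo formula is shown in \cite{bbo} to be bounded, and the existence of the conductivity is left open. The diffusive results that we know of use a noise that destroys momentum, and with it the sound waves. This is the case for the convergence of the Green-Kubo formula with velocity flips \cite{beo}, and for the fluctuation theorem of \cite{os}, where the noise also moves the positions. When momentum is conserved, hydrodynamic limits are available on the Euler time scale \cite{ovy}, on which heat does not diffuse.

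In this article we keep the noise of \cite{bbo,bo} and treat the unpinned anharmonic crystal in $d\ge3$. We prove that the conductivity exists and that it governs the diffusion of the energy correlations. The anharmonicity must be small, but neither it nor the noise is rescaled.

The main point is to show that no part of the Dirichlet form of $(\lambda-L)^{-1}j$ escapes to large scales as $\lambda\to0$, where $L$ is the generator and $j$ the energy current. For asymmetric lattice gases in $d\ge3$ this is done by expanding in polynomials that are orthogonal for a product measure \cite{ly,bem}. Here the Gibbs measure is massless and not Gaussian, and the noise does not see the positions. We replace the expansion by a conditioning on a noisy observation of the conserved fields at wave numbers below a cutoff $K$. This conditioning commutes with the linear sound waves. The rest of its commutator with $L$ is controlled by the part of the dissipation carried by wave numbers below $K$ (Proposition \ref{p:key}). The resulting inequality improves itself when $K$ decreases.

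Several tools are borrowed. We use the Helffer-Sj\"ostrand representation \cite{hs,ns}, correctors estimated by the Poincar\'e inequality as in stochastic homogenization \cite{go}, the commutator methods of Kohn and Villani \cite{kohn,vil}, and Widman's hole filling \cite{wid}. Conditioning a log-concave measure on Gaussian observations is also the idea behind stochastic localization \cite{eld}.

Large anharmonicity remains open. Apart from uniform convexity, smallness is needed only for the static Lemmas \ref{l:stein} and \ref{l:cv}. We do not treat the attenuation of sound, or states out of equilibrium.

\section{The dynamics}

Let $d\ge3$. The atom $x\in\Z^d_N=(\Z/N\Z)^d$ has displacement $q_x\in\R^d$ and momentum $p_x\in\R^d$. For a bond $b=(x,y)$, $y=x+\mb e_i$, we set $\nabla_bh=h_y-h_x$. Then $\Delta=-\nabla^*\nabla$. We write $r=\nabla q$ and $\varpi=\nabla p$. All observables are functions of $(r,p)$. The Hamiltonian is
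\[
\mc H=\sum_xe_x,\qquad e_x=\frac{|p_x|^2}2+\frac12\sum_{b\ni x}V(r_b),\qquad V(r)=\frac{|r|^2}2+\delta\psi(r),
\]
where $\psi:\R^d\to\R$ is smooth and even, with bounded derivatives of every order $\ge2$. The generator is $L=A+\gamma S$, with $\gamma>0$ and
\begin{gather*}
A=\sum_x\big(p_x\cdot\partial_{q_x}-\partial_{q_x}\mc H\cdot\partial_{p_x}\big),\qquad
S=\frac1{d-1}\sum_b\sum_{i<j}(X_b^{ij})^2,\\
X^{ij}_b=\varpi_b^j(\partial_{p_y^i}-\partial_{p_x^i})-\varpi_b^i(\partial_{p_y^j}-\partial_{p_x^j}).
\end{gather*}
The noise rotates $\varpi_b$ at fixed $p_x+p_y$, so it conserves $\mc H$ and $\sum_xp_x$. Locally,
\begin{equation}\label{cons}
Le_x=(\nabla^*j)_x+\gamma\Delta|p_x|^2,\qquad j_b=-\tfrac12V'(r_b)\cdot(p_x+p_y).
\end{equation}

We start from the Gibbs measure $\nu_N\propto e^{-\beta\mc H}$, which is invariant. By Appendix \ref{app}, local space-time correlations converge as $N\to\infty$. The limits are the correlations of the infinite crystal at zero tilt, in which we define
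\begin{gather*}
C_j(t)=\sum_{x\in\Z^d}\E\big[j_{x,x+\mb e_1}(t)\,j_{0,\mb e_1}(0)\big],\\
\sigma_{\ve,t}(F,H)=\ve^d\sum_{x,y\in\Z^d}F(\ve x)H(\ve y)\Cov\big(e_x(\ve^{-2}t),e_y(0)\big).
\end{gather*}
The Appendix also shows that the first series converges absolutely, and that the specific heat $c_v=\beta^2\lim_NN^{-d}\Var\mc H\ge d/2$ exists.

\begin{theorem}\label{main}
For every $d\ge3$, $\gamma>0$, $\beta>0$ and $\psi$ there is $\delta_0>0$ such that the following holds for $|\delta|\le\delta_0$.

{\rm(i)} The Green-Kubo conductivity
\[
\kappa=\gamma d+\beta^2\lim_{t\to\infty}\int_0^t\Big(1-\frac st\Big)C_j(s)\,ds
\]
exists, and $\gamma d\le\kappa<\infty$.

{\rm(ii)} Let $D=\kappa/c_v$. For $t>0$ and $F,H$ continuous with compact support,
\[
\lim_{\ve\to0}\sigma_{\ve,t}(F,H)=\frac{c_v}{\beta^2}\iint F(u)H(v)\,\frac{e^{-|u-v|^2/4Dt}}{(4\pi Dt)^{d/2}}\,du\,dv .
\]
\end{theorem}

Rescaling $(q,p)$ by $\sqrt\beta$ only changes $\psi$, so we take $\beta=1$. The proof is carried out on tori whose size is a large power of the time scale.

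\section{Equilibrium estimates}

\subsection*{Conventions}
A field is a function on sites or bonds. For fields, the dot and $|\cdot|$ are the Euclidean product and norm, and $|\cdot|_s$ is the $\ell^s$ norm. For linear maps, $|\cdot|$ is the operator norm. For random fields, $\langle U,W\rangle=\E\,U\cdot W$ and $\|U\|^2=\langle U,U\rangle$. We relabel and normalize the $X_b^{ij}$ so that $\gamma S=\sum_aX_a^2$. The operators $A$ and $X_a$ are antisymmetric. We set
\[
\mc D(w)=\sum_a\|X_aw\|^2,\qquad G_\lambda=(\lambda-L)^{-1},\qquad j(g)=j\cdot g .
\]
We write $e(h)=\sum_xh_x(e_x-\E e_x)=\ms k(h)+\ms v(h)$, where $\ms k$ is the kinetic and $\ms v$ the potential part. The covariance of $e$ is a Fourier multiplier $\mf c(k)$.

The proof has a small parameter $\eta=1/n$, $n\in\mathbb N$, which is fixed in Sections \ref{s:gk} and \ref{s:end}. We choose $\delta_0$ after $\eta$, and $N$ is always large depending on $\eta$. \emph{Constants $c,C$ do not depend on $\eta$}, and exponents of $N,K,\lambda,\mu$ denoted by these letters depend only on $d$. We write
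\begin{itemize}
\item $U\preceq a$ if $\|U\|_{L^s}\le C_{\eta,s}N^{C\eta}a$ for every $s<\infty$;
\item $U=O_2(a)$ if this bound holds for $s=2$.
\end{itemize}
A quantity is \emph{negligible} if it is $O(N^{-c/\eta})$. An event is \emph{overwhelming} if its complement has probability $O(N^{-s})$ for every $s$. If $U\preceq a$, then $|U|\le N^{C\eta}a$ on an overwhelming event. So if $a\le N^C$ and $\|W\|_{L^4}\le N^C$, then $\|UW\|\preceq a\|W\|$ up to a negligible term. We use this without comment.

Let $P_K$ be the projection on the wave numbers $k\in[-\pi,\pi)^d$ with $\max_i|k_i|\le K$. The Fourier transform is unitary. A \emph{plane wave} is a field of norm one with wave numbers $\pm k$. Set
\[
\mc I=\nabla(-\Delta)^{-1}(1-P_0),\qquad \mc R=\nabla\mc I^*.
\]
Thus $\nabla^*\mc I=1-P_0$, and $\mc R$ projects on the space $\mc G$ of gradients. Since $d\ge3$,
\begin{equation}\label{ir}
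N^{-d}\sum_{0<|k|\le K}|k|^{-2}\le CK .
\end{equation}
So the rows and columns of $\mc IP_K$ have norm at most $CK^{1/2}$. By the Mikhlin and M.~Riesz theorems, $\mc R$, $P_K$, $K\mc I(1-P_K)$ and $K^{-1}\nabla P_K$ are bounded on $\ell^s$, $1<s<\infty$, uniformly in $N$ and $K$. We denote by $\varsigma$ an independent field of random signs. For $K\ge1/N$ it satisfies $|P_K\varsigma|_\infty\preceq K^{d/2}$.

Let $\partial$ be the Euclidean gradient in $(r,p)$, $r\in\mc G$. Functions of $r$ are extended off $\mc G$ by composing with $\mc R$. For a vector field $Y$ let $\partial^*Y=Y\mc H-\operatorname{div}Y$, so that $\langle\partial^*Y,w\rangle=\E\,Yw$. For small $\delta$ we have $\partial^2\mc H\ge1/2$. Hence the Poincar\'e inequality holds for $\nu_N$, and also after restriction to a convex set or conditioning on linear functions \cite{bl}. In particular $d/2\le\mf c\le C$. By \cite{ht}, the Poincar\'e inequality implies, for functions $T$ with values in symmetric matrices of any size and integers $s\ge1$,
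\begin{equation}\label{ht}
\E\tr(T-\E T)^{2s}\le C_s\,\E\tr\Big(\sum_i(\partial_iT)^2\Big)^s .
\end{equation}

\subsection*{Tame maps}
Consider a multilinear form $T(\phi_1,\dots,\phi_l)$ in $l\ge2$ fields, which depends smoothly on $(r,p)$ and is covariant under translations. We call it \emph{tame} if
\[
|T|\le C_\eta N^{C\eta}(1+|r|_\infty+|p|_\infty)^C\prod_i|\phi_i|_{s_i}\qquad\text{whenever }\sum_i\frac1{s_i}=1,
\]
and if each derivative obeys such a bound, the directions of differentiation being additional arguments. Only a bounded number of derivatives is ever used. A linear map $m$ is tame if $\phi\cdot m(g)$ is, and centred if $\E m=0$. The four multipliers above are tame, because $|\cdot|_\infty\le|\cdot|_{d/\eta}\le CN^\eta|\cdot|_\infty$. Compositions, pointwise products and expectations preserve tameness. For $m$ tame and centred and $g$ deterministic, the Poincar\'e inequality gives
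\begin{equation}\label{spec}
\|\widehat{m(g)}(k)\|^2\preceq N^{-d}|g|^2 .
\end{equation}

\begin{lemma}\label{l:stein}
Let $|\delta|\le\delta_0(\eta)$. There are tame maps $\tau,\ms b$ with values in $\mc G$, depending only on $r$, and a symmetric multiplier $\omega$ with $c|k|\le\omega(k)\le C|k|$, such that
\[
\partial^*\tau(\nabla h)=q\cdot\omega^2h,\qquad\E\tau=\mc R,\qquad\partial^*\ms b(h)=\ms v(h).
\]
The map $\tau$ is even in $r$ and $\ms b$ is odd. Moreover $|\tau|\le C$ and
\begin{equation}\label{sharp}
|\partial(\phi\cdot\tau g)|_3\le C|\phi|_6|g|_6,\qquad
|\partial^2(\phi\cdot\tau g)\phi'|\le C|\phi|_6|\phi'|_6|g|_6 .
\end{equation}
\end{lemma}

\begin{proof}
Consider the auxiliary diffusion $dr_t=-\mc RV'(r_t)dt+\sqrt2\,\mc R\,dB_t$, with generator $-\partial^*\partial$. Its derivative $J_t$ in $r_0$ solves
\[
\dot J=-J-\delta\mc R\psi''(r_t)J,\qquad J_0=\mc R .
\]
For small $\delta$, the propagator of this equation over a time $t$ has norm at most $e^{-t/2}$ on $\ell^s$, for $s$ between $d/\eta$ and its conjugate. So it has norm at most $CN^\eta e^{-t/2}$ on every $\ell^s$. By Duhamel's formula, the higher derivatives of $r_t$ are finite sums of time integrals of compositions of propagators, $\mc R$, and pointwise products with derivatives of $\psi''$. By H\"older's inequality they obey the tame bounds with an extra factor $e^{-t/2}$. When all exponents involved lie in $[6/5,6]$, the constant is simply $Ce^{-t/2}$. Gronwall's inequality in $\ell^{d/\eta}$ also gives $|r_t|_\infty\preceq1+|r_0|_\infty$, given $r_0$ and uniformly in $t$.

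Now apply the identity
\[
f-\E f=\partial^*\int_0^\infty\E\big[J_t^*\partial f(r_t)\,\big|\,r_0\big]dt .
\]
For $f=\ms v(h)$ the integral defines $\ms b(h)$. For $f=g\cdot r$ it defines a map $\tau_0(g)$, whose mean $\bar\tau$ is the covariance of $r$. For small $\delta$, $\bar\tau-\mc R$ has norm at most $1/2$ on $\ell^s$ in the above range. Hence $\bar\tau$ is inverted on $\mc G$ by a Neumann series. Take $\tau=\tau_0\bar\tau^{-1}\mc R$ and $\omega^2=\nabla^*\bar\tau^{-1}\nabla$. The parities hold because $V$ is even.
\end{proof}

\begin{lemma}\label{l:conc}
Let $1/N\le K\le\pi$ and $P=P_K$.

{\rm(i)} If a bilinear form $T$ satisfies
\[
\sup_{|g|\le1}\big(|\partial T(Pg,P\varsigma)|+|\partial T(P\varsigma,Pg)|\big)\preceq a,
\]
then $|P(T-\E T)P|\preceq a$. In particular $|P(m-\E m)P|\preceq K^{d/2}$ for tame $m$.

{\rm(ii)} Let $m,U$ be tame, with $|P\,\E m\,P|\preceq K^{d/2}$. Let $\ms q$ be a centred field with tame differential. Then the gradients of
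\[
\ms q\cdot Pm(Pg)\qquad\text{and}\qquad\tr\big[P\,\partial m(Pg)\,U\big]
\]
are $\preceq K^{d/2}$ as linear maps of $g$. The same holds for $\partial^*Pm(Pg)$ if the values of $m$ are vector fields.
\end{lemma}

\begin{proof}
(i) Apply \eqref{ht} to the symmetric matrix with off-diagonal blocks $PTP$ and $PT^*P$. We have $\sum_i|P\partial_iTPg|^2=\E_\varsigma|\partial T(P\varsigma,Pg)|^2$, and similarly for $T^*$. Replacing the trace by the operator norm costs $CN^{d/2s}\le N^\eta$ for large $s$.

(ii) The gradient of the first function is bounded by tame factors times $|P\ms q|_\infty+|PmP|$. Both terms are $\preceq K^{d/2}$, by the scalar case of \eqref{ht} and by (i). The trace equals $\E_\varsigma\,P\varsigma\cdot\partial m(Pg)[UP\varsigma]$, whose gradient is $\preceq K^d$. Finally, $\partial^*Pm$ is the difference of two such functions, with $\ms q=(V'(r),p)$ and $U=1$.
\end{proof}

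\section{Energy and momentum currents}\label{s:cur}

We call $K$ a \emph{cutoff} if $N^{-1/6}\le K\le N^{-\sqrt\eta}$. Then a number that is $\preceq K^{1/2}$ is at most $K^{1/4}$. Fix a cutoff, write $P=P_K$, and call a field $g$ \emph{slow} if $Pg=g$. A \emph{flow} is a linear map from slow fields to families of functions $\Phi(g)=(\Phi_a(g))_a$. We set $X^*\Phi=-\sum_aX_a\Phi_a$, so that $\langle X^*\Phi(g),w\rangle=g\cdot\E\,\Phi^*Xw$. We shall write the currents in the form $X^*\Phi$, up to remainders.

The letter $\ms Q$ stands for any covariant matrix of finite range whose entries are fixed local polynomials in $p$. Let $\ms q_x$ be the translates of a centred local polynomial in $p$ of degree at most two. Then
\begin{equation}\label{move}
\ms q\cdot\nabla^*g=X^*\ms Qg .
\end{equation}
Indeed, in a large enough cube $B$, the operator $\sum_{a\in B}X_a^2$ is symmetric on the polynomials of degree at most two. Its kernel consists of functions invariant under the exchanges $\varpi_b\to-\varpi_b$, hence under all permutations of the momenta in $B$. So $\ms q_y-\ms q_x$ is in its range. In \eqref{move}, $g$ may depend on $r$. Thus for any $m=m(r)$,
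\begin{equation}\label{move2}
\ms q\cdot m=X^*\ms Q\mc I(1-P)m+\ms q\cdot Pm .
\end{equation}

\subsection*{Noise currents}
By \eqref{move} there are flows of the form $\ms Qg$ such that $p\cdot\nabla^*g=X^*\Phi^p(g)$ and $\ms k(\nabla^*g)=X^*\Phi^{\ms k}(g)$.

\subsection*{Hamiltonian energy current}
We have $j(g)=p\cdot m^j(g)$, where the map $m^j(g)_x=-\frac12\sum_{b\ni x}g_bV'(r_b)$ is tame and centred. So \eqref{move2} applies, and we call the resulting flow $\Phi^j$. For any deterministic $g$, \eqref{spec} holds for $m^j$ with a plain constant $C$. By \eqref{ir} and the independence of $r$ and $p$, for all $K'\le\pi$,
\begin{equation}\label{jlow}
\|j(g)-X^*\ms Q\mc Im^j(g)\|\le CN^{-d/2}|g|,\qquad\|\ms Q\mc IP_{K'}m^j(g)\|\le CK'^{1/2}|g| .
\end{equation}
In particular
\begin{equation}\label{h-1}
|\langle j(g),w\rangle|\le C|g|\big(\mc D(w)^{1/2}+N^{-d/2}\|w\|\big).
\end{equation}

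\subsection*{Hamiltonian momentum current}
The stress depends only on $r$, so it cannot be of the form $X^*\Phi$. We correct the momentum by
\[
\mc C(g)=p\cdot\chi(g)=\varphi\cdot\tau g,\qquad\chi(g)=\mc I^*(1-P)\tau g,\qquad\varphi=\mc I(1-P)p .
\]
Set $v(g)=\partial_r\mc C(g)$, and let $m^s(g)_b$ be the $d\times d$ matrix $\partial_{r_b}\nabla_b\chi(g)$. The map $m^s$ is odd in $r$, hence centred. It is tame because
\begin{equation}\label{ms}
\phi\cdot m^s(g)=\E_\varsigma\,(\phi\varsigma)\cdot\partial_r\big[(1-P)\varsigma\cdot\tau g\big],\qquad(\phi\varsigma)_b=\phi_b\varsigma_b .
\end{equation}
We have $A(p\cdot h)=-\partial^*\nabla h$ and $A\mc C=-\partial^*\nabla\chi+\sum_b(\varpi_b\cdot v_b-\tr m^s_b)$.

At fixed $p_x+p_y$, the derivative of $v_b$ in $\varpi_b$ is $m_b^s/2$. The vector field $(|\varpi_b|^2v_b-(\varpi_b\cdot v_b)\varpi_b)\cdot\partial_{\varpi_b}$ is a combination of the $X_b^{ij}$. Applying $\partial^*$ to it gives
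\[
(d-1)\,\varpi_b\cdot v_b-\tfrac12\big(|\varpi_b|^2\tr m^s_b-\varpi_b\cdot m^s_b\varpi_b\big).
\]
Hence, with the centred polynomial $\ms q_b=(|\varpi_b|^2I-\varpi_b\otimes\varpi_b)/(2d-2)-I$, Lemma \ref{l:stein} gives for slow $h$
\begin{equation}\label{mom}
\begin{split}
A\big(p\cdot h+\mc C(\nabla h)\big)={}&-q\cdot\omega^2h+X^*\ms Qv(\nabla h)\\
&+\ms q\cdot m^s(\nabla h)+\partial^*P(\tau-\mc R)\nabla h .
\end{split}
\end{equation}

\subsection*{The slow variables}
For a slow triple $h=(h^q,h^p,h^e)$ put
\[
\Xi(h)=q\cdot\omega h^q+p\cdot h^p+\mc C(\nabla h^p)+e(h^e),\qquad A_0h=(-\omega h^p,\omega h^q,0).
\]
For such triples, $\nabla h$ means $(\nabla h^p,\nabla h^e)$. Collecting \eqref{cons}, \eqref{move2} and \eqref{mom},
\begin{equation}\label{slow}
\begin{gathered}
X\Xi(h)=\Phi^\Xi(\nabla h),\qquad A\Xi(h)=\Xi(A_0h)+\mc J(h),\\
\mc J(h)=X^*\Phi^{\mc J}(\nabla h)-X^*\Phi^0(\omega h^q)+\ms r(\nabla h).
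\end{gathered}
\end{equation}
Here $\Phi^0(h)=\ms Q\mc I\chi(\nabla h)$ comes from $\mc C(\nabla h)=X^*\Phi^0(h)$. By Lemma \ref{l:conc}(ii), the remainder satisfies $|\partial\ms r|\preceq K^{3/2}$. The \emph{main flows} $\Phi^p,\Phi^{\ms k},\Phi^j,\Phi^\Xi,\Phi^{\mc J}$ are sums of flows of three types:
\begin{itemize}
\item[(I)] $\ms Qg$ and $\ms Q(1-P)\tau g$;
\item[(II)] $\ms Q\mc I(1-P)m(g)$, with $m=m^j$ or $m=m^s$;
\item[(III)] $\ms Qv(g)$.
\end{itemize}

\begin{lemma}\label{l:flow}
Let each of $\Phi,\Phi'$ be a main flow or $\Phi^0$, and let $T=\Phi^*\Phi'$.

{\rm(i)} $K\Phi$ is tame, $|\Phi|\preceq1$ and $|\Phi^0|\preceq K^{1/2}$. Also $K\partial\mc C$ is tame, and $|\partial\mc C|\preceq1$ on slow fields.

{\rm(ii)} For deterministic slow $g'$, $\sup_{|g|\le1}|\partial T(g,g')|\preceq K^{-1}|g'|_\infty$.

{\rm(iii)} $|T-\E T|\preceq K^{1/2}$ and $|\E T|\le C$. So $|\Phi|\le C$ on an overwhelming event.

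{\rm(iv)} If $\Phi_K,\Phi_{K'}$ are the same main flow for cutoffs $K'\le K$, then $|(\Phi_K-\Phi_{K'})P_{K'}|\preceq K^{1/2}$.
\end{lemma}

\begin{proof}
(i) Tameness follows from that of $K\mc I(1-P)$. Let $m$ be tame and centred. Summing Lemma \ref{l:conc}(i) over dyadic $K_1\ge K$ gives
\begin{equation}\label{dyad}
|\mc I(1-P)mP|\preceq\sum K_1^{-1}K_1^{3/2}\le C .
\end{equation}
This handles type (II) and $\partial_p\mc C=\chi$. Likewise $|\Phi^0|\preceq K\sum K_1^{-2}K_1^{3/2}\le CK^{1/2}$. Type (I) is tame. For type (III) and $\partial_r\mc C=v$, use $|\varphi|_\infty\preceq1$.

(ii) We have $|\Phi'(g')|_\infty\preceq|g'|_\infty$. This is clear for types (I) and (III). For type (II) it follows from the scalar case of \eqref{ht}, since the rows of $\mc I(1-P)$ are bounded in $\ell^2$. The same argument covers $\Phi^0$, with $m=\chi\nabla P$. Now differentiate $\Phi(g)\cdot\Phi'(g')$ and use (i).

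(iii) The first bound follows from (ii) and Lemma \ref{l:conc}(i). Since $\E\Phi^*\Phi$ is a multiplier, for the second it suffices to show $\|\Phi(g)\|\le C$ for main flows and plane waves $g$. These satisfy $|g|_6\le CN^{-d/3}$. Type (I) is immediate. For type (III), \eqref{sharp} gives $|\ms Qv|\le C|\ms Q|_6|\varphi|_6|g|_6$, and the first two factors have moments of order $N^{d/6}$. For type (II), \eqref{sharp} and \eqref{ms} give $|\partial(\phi\cdot m^s(g))|\le CN^{d/6}|\phi|_6|g|_6$, and $m^j$ obeys the same bound. With $\phi=(1-P)\mc I^*\varsigma$, the Poincar\'e inequality gives
\[
\|\mc I(1-P)m(g)\|^2=\E(\phi\cdot m(g))^2\le CN^{d/3}|g|_6^2\,\E|\phi|_6^2\le C .
\]

(iv) The difference is a sum of terms in which one factor $1-P$ is replaced by $P_K-P_{K'}$. In type (I) this gains $K^{3/2}$ by Lemma \ref{l:conc}(i). In \eqref{dyad} it restricts the sum to $K_1\le K$. In \eqref{ms} it gains $K^{3/2}$, and in $|\varphi|_\infty$ it gains $K^{1/2}$.
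\end{proof}

\section{A hypoelliptic estimate}

We show that, for solutions of the resolvent equation, the noise controls all derivatives along local directions that conserve energy and momentum.

Let $\mf b=N^{\eta^2}$, let $B_x$ be the cube of side $n$ with corner $x$, and let $\rho_x=\sum_{b\subset B_x}|\varpi_b|^2$. Fix a smooth function $\phi_0$ with $\phi_0(s)=1/s$ for $s\ge1/2$. Define the vector fields
\begin{gather*}
\Theta_x=\mf b^2\phi_0(\mf b^2\rho_x)\sum_{b=(y,z)\subset B_x}\varpi_b\cdot(\partial_{p_z}-\partial_{p_y}),\\
\mc P_x=\partial_{p_x}-p_x\Theta_x,\qquad Z_x=\partial_{q_x}-\sum_y(\partial_{q_x}e_y)\Theta_y .
\end{gather*}
For a function $w$, let $\bT,\mb P,\mb Z$ be the fields $(\Theta_xw)$, $(\mc P_xw)$, $(Z_xw)$. Then $\sum_x\mb Z_x=0$ and
\begin{equation}\label{dw}
dw=\mb Z\cdot dq+\mb P\cdot dp+\bT\cdot de .
\end{equation}
Let $\Omega_0=\{|r|_\infty,|p|_\infty<2\mf b\}$, a convex and overwhelming event. Let $\Omega$ be the part of $\Omega_0$ where all $\rho_x>\mf b^{-2}/2$. On $\Omega$ we have $\Theta_x\mc H=1$. Since $\rho_x$ is a nondegenerate quadratic form in at least $n^3$ Gaussian variables,
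\begin{equation}\label{cold}
\nu_N(\rho_x\le\mf b^{-2})\le C_\eta N^{-n}.
\end{equation}

Let $N^{-1/2}\le\mu\le1$. A \emph{source} is a function $f=j(g)+f_0$, where $|g|\le C$ and $f_0=e(h)+\ms k(h')$ with $|h|+|h'|\le C\sqrt\mu$. By \eqref{h-1},
\begin{equation}\label{energy}
\mu\|G_\mu f\|^2+\mc D(G_\mu f)\le C .
\end{equation}
Let $\partial'$ be the gradient in the coordinates $(q,p)$.

\begin{proposition}\label{p:hypo}
For each source $f$ there is a smooth $w$ with compact support such that $\|(\mu-L)w-f\|$ and $\|1_{\Omega^c}\partial w\|$ are negligible, $\sup|w|+\|Xw\|_{L^4}\le N^C$, and
\[
\|\mb Z\|+\|\nabla\mb P\|+\|\nabla\bT\|\preceq1,\qquad\|\mb P\|+\|\bT\|+\|\partial'Xw\|\preceq\mu^{-1}.
\]
\end{proposition}

The difference $w-G_\mu f$ has negligible norm and Dirichlet form. In the following sections, $G_\mu f$ is replaced by this $w$ whenever these bounds are needed.

\begin{proof}
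\emph{Step 1: construction.} Choose a smooth $\mc V\ge0$ which is at least $N^{n/10}$ off $\Omega$, and vanishes when $|r|_\infty,|p|_\infty\le\mf b$ and all $\rho_x\ge\mf b^{-2}$. Let $\tilde f$ be $f$ times a smooth cutoff at $\mc H\simeq N^{d+1}$. Below this energy we can take $\mc V+|\partial\mc V|\le N^{C+n/10}$. Solve
\[
\partial_tw_t=(L-\mu-\mc V)w_t+\tilde f,\qquad w_0=0 .
\]
By the Feynman-Kac formula and the conservation of $\mc H$, $w_t$ is smooth, supported in $\{\mc H\le CN^{d+1}\}$ and bounded by $N^C$. By \eqref{cold}, $\mc Vw_t$ and $w_t\partial\mc V$ are negligible in $L^2$. We define $w$ as the average of $w_t$ over $0\le t\le e^N$. It solves the equation up to a negligible error. By convexity it suffices to bound time averages of squared norms. By \eqref{h-1}, the time average of $\mc D(w_t)$ is at most $C$. We now write $w$ for $w_t$.

\emph{Step 2: conservative fields.} For each cube of side $n+1$, take a basis of the infinitesimal rotations of the space of momenta with zero sum in the cube. Let $Y$ be the family of all these vector fields, together with the $X_a$. Set $W_a=[X_a,A]$ and $W'_a=[X_a,W_a]$. Bold letters denote these families applied to $w$. Put
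\[
\ms z=\|\mb Z\|,\qquad\ms y=\|\mb Y\|+N^{C}\|1_{\Omega^c}\partial w\|,\qquad\mf a=\mf b^{C},
\]
with $C$ large, depending only on $d$.

Call a vector field \emph{conservative} if it annihilates $\mc H$ and $\sum p_x$ on $\Omega$, and \emph{vertical} if it has no $q$ component. The fields $\nabla_b\mc P$ and $\nabla_b\Theta$ are both, and each is supported in a cube of side $n+1$. Let $p^\circ$ be the zero sum part of $p$ in that cube. Such a field $U$ equals $(U\wedge p^\circ)p^\circ/|p^\circ|^2$ on $\Omega$, which is a combination of rotations. So $\|\nabla\mb P\|+\|\nabla\bT\|\le\mf a\ms y$.

By \eqref{dw}, a local conservative field is a combination of $Z$, $\nabla\mc P$ and $\nabla\Theta$ on $\Omega$. Hence each of the finitely many local conservative families $U$ met below satisfies $\|Uw\|\le\mf a(\ms y+\ms z)$, and $\|Uw\|\le\mf a\ms y$ if it is vertical.

For $U=Y,\mc P,\Theta,W,W'$, the functions $U\mc H$ and $U\sum p_x$ are constant on $\Omega$. So the commutators of $U$ with $A$ and $X_a$ are conservative. Since $[U,X^2]=2X[U,X]+[[U,X],X]$, for $U=Y,\mc P,\Theta$ and any family $\mb f$ we get
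\begin{equation}\label{comm}
\begin{split}
|\langle[U,A]w,\mb f\rangle|&\le\mf a(\ms y+\ms z)\|\mb f\|,\\
|\langle[U,\gamma S]w,\mb f\rangle|&\le\mf a\ms y\big(\|\mb f\|+\mc D(\mb f)^{1/2}\big).
\end{split}
\end{equation}
For $U=W,W'$ this holds with $\ms y+\ms z$ in both lines. For $U=Z$ it holds with $\nabla\mb f$ in place of $\mb f$ on the right. Indeed
\[
h\cdot Z=h\cdot\partial_q-\tfrac12\sum_{b=(x,y)}\nabla_bh\cdot V'(r_b)(\Theta_x+\Theta_y).
\]
So its commutators have the form $\sum_b\nabla_bh\cdot U_b$ with $U_b$ local and conservative, and vertical in the case of the noise.

We need two more identities. The $q$ component of $[\Theta_x,A]$ is a multiple of that of $\sum_{a\in B_x}W'_a$. So $[\mc P_x,A]-Z_x$ is a local combination of the $W'_a$ plus a vertical conservative field. Also, by antisymmetry, for $X=X_a$, $W=W_a$, $W'=W_a'$,
\[
\|W'w\|^2=-2\langle Ww,XW'w\rangle+\langle Xw,[W,W']w\rangle-\langle Ww,[W',X]w\rangle .
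\]
Summing over $a$ gives
\begin{equation}\label{kohn}
\|\mb W'\|^2\le2(\|\mb W\|+\ms y)\big(\mc D(\mb W')^{1/2}+\mf a(\ms y+\ms z)\big).
\end{equation}

\emph{Step 3: a Lyapunov function.} With $\Gamma=(-\Delta)^{1/2}$, let
\begin{align*}
\mc Q={}&\mf a^{-3}\big(|\mb W|^2+|\mb W'|^2+|\Gamma^{-1/2}\mb Z|^2+\mu|\mb P|^2+\mu|\bT|^2\big)\\
&+\mf a^3|\Gamma^{1/2}\mb P|^2+\mf a^{21}|\mb Y|^2-\mb P\cdot\mb Z-\mf a^9\,\mb X\cdot\mb W .
\end{align*}
The two cross terms are at most half of the other terms. In particular $\mc Q\ge N^{-C}|\partial w|^2$. Let $\mc E$ be the sum over $a$ of the expectations of $\mc Q$ with every family $\mb f$ replaced by $X_a\mb f$. Let $\mc S=\ms z^2+\mc E+\mu\E\mc Q$. The derivative of $\E\mc Q$ is $-2\mc E-2\E(\mu+\mc V)\mc Q$, plus commutator and source terms.

The commutators of $\mc P$ and $X$ with $A$ in the cross terms give at most
\[
-\ms z^2+\mf a\ms z(\|\mb W'\|+\ms y)-\mf a^9\|\mb W\|^2 .
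\]
By \eqref{comm}, the first line of $\mc Q$ contributes at most $C\mf a^{-1/2}(\mc S+\ms y^2)$. Since $\mc D(\mb X)\le2\mf a^{-21}\mc E$,
\[
\mf a^9|\langle[W,L]w,\mb X\rangle|\le C\mf a^{-1/2}(\mc S+\ms y^2)+C\mf a^{10}\ms y(\ms y+\ms z).
\]
All other commutators with $L$ are bounded by $\mf a^C\ms y(\ms y+\mc S^{1/2})$, by \eqref{comm} and $\|\Gamma\mb P\|\le\mf a\ms y$. By \eqref{kohn} and $\mc D(\mb W')\le2\mf a^3\mc E$,
\[
\mf a\ms z\|\mb W'\|\le\tfrac14\ms z^2+\mf a^{-1}\mc S+C\mf a^8(\|\mb W\|^2+\ms y^2).
\]
Each family applied to $\tilde f$ has norm at most $\mf a$, and $Z\tilde f$ is $\nabla^*$ of a field of norm at most $\mf a$. So the source terms are at most $\mf a^C(\ms y+\mc S^{1/2})$. The terms containing $w\partial\mc V$ obey the same bound. Altogether,
\begin{equation}\label{lyap}
\frac d{dt}\E\mc Q+\frac12\mc S+2\E\mc V\mc Q\le\mf a^C(1+\ms y^2).
\end{equation}

\emph{Step 4: rotations.} Write $(i,b)=\mb e_i\otimes(\delta_y-\delta_x)$. Each $X_a$ is a multiple of some $(i,b)\wedge(j,b)$. Let $l\ne i,j$, which is possible as $d\ge3$. If $i\ne j$ and the bonds $b',b''$ meet, or if $b'=b''$, then
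\[
\big[(i,b)\wedge(l,b'),\,(l,b'')\wedge(j,b'')\big]
\]
is a nonzero multiple of $(i,b)\wedge(j,b'')$. Following a path of bonds, we see that brackets of length at most $n'=Cn$ span all rotations of a cube. By the ball-box estimate \cite{nsw}, for $s\le1$ the rotation $e^{sY}$ is reached by a path tangent to the $X_a$ of the cube, of length at most $C_\eta s^{1/n'}$. Hence
\[
\|w\circ e^{sY}-w\|^2\le C_\eta s^{2/n'}\sum_{a\in\text{cube}}\|X_aw\|^2 .
\]
Apply this to $w$ and to $Yw$ in the identity
\[
sYw=w\circ e^{sY}-w-\int_0^s\big((Yw)\circ e^{s'Y}-Yw\big)ds' .
\]
We get $\|\mb Y\|^2\le C_\eta(s^{-2}\mc D(w)+s^{2/n'}\mc E)$. Take $s=\mf a^{-Cn}=N^{-C\eta}$. The right side of \eqref{lyap} is then at most $\frac14\mc E+\E\mc V\mc Q+N^{C\eta}(1+\mc D(w))$. So the time averages of $\mc S$, $\ms y^2$ and $\E\mc V\mc Q$ are $\preceq1$. This proves the bounds on $\mb Z,\mb P,\bT$ and $1_{\Omega^c}\partial w$.

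By \eqref{dw}, $\|\partial'w\|^2\preceq\mu^{-2}$ in time average. The commutators of $\partial'$ with $A$ and $X_a$ are local with bounded coefficients, so
\[
\frac d{dt}\|\partial'w\|^2+\mc D(\partial'w)\le C\|\partial'w\|^2+C .
\]
This bounds $\partial'Xw$. Finally, an integration by parts gives $\|X_aw\|_{L^4}^2\le3\sup|w|\,\|X_a^2w\|$, which we apply to the averaged function.
\end{proof}

\section{Boltzmann-Gibbs principle}

Fix a cutoff $K$. Let $\zeta$ be an independent centred Gaussian slow triple with covariance $\Sigma=K^{-2}(N^{-2}-\Delta)$. We observe
\[
\xi=\Xi+\zeta .
\]
By \eqref{ir}, the score $\ms s=\Sigma^{-1}\zeta$ satisfies $|\ms s|_\infty+K^{-1}|\nabla\ms s|_\infty\preceq K^{3/2}$. For $w$ as in Proposition \ref{p:hypo}, set
\[
\bar w(\xi)=\E[w|\xi],\qquad w'=w-\bar w,\qquad g_w=\nabla\partial_\xi\bar w .
\]
Given $\xi$, the density of $(r,p)$ is proportional to $\exp(-\mc H-\frac12|\Sigma^{-1/2}(\xi-\Xi)|^2)$. Hence
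\begin{gather}
\partial_\xi\bar w=-\E[w'\ms s|\xi]=\Sigma^{-1}\E[w'\Xi|\xi],\label{score}\\
\E[w'\partial^*Y|\xi]=\E[Yw|\xi]+\E[w'(Y\Xi)(\ms s)|\xi].\label{ibp}
\end{gather}
In identities that are linear in a slow field $g$, the symbol $O_2$ refers to the norm of the linear form. They can therefore be used with $g$ depending on $\xi$.

\begin{lemma}\label{l:bl}
{\rm(i)} $\|w'\|\preceq K^{-1}$.

{\rm(ii)} Let $f(g)$ be a function of $(r,p,\xi)$, linear in $g$, which is bounded together with its gradient by $N^C|g|$ times a polynomial. Suppose that its gradient at fixed $\xi$ is $\alpha(g)+(\partial\Xi)(h(g))$, with $|\alpha|+|\Sigma^{1/2}h|\preceq a$ and $a\ge1/N$. Then $\E[w'f(g)|\xi]=O_2(a/K)$.
\end{lemma}

\begin{proof}
We first modify the joint law so that the conditional laws become log-concave. Let $\mc K$ be the convex set of slow triples with $|h|_\infty+K^{-1}|\nabla h|_\infty\le N^\eta K^{3/2}$, and let
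\[
U(\zeta)=\max_{h\in\mc K}\big(h\cdot\zeta-\tfrac12h\cdot\Sigma h\big).
\]
Under the modified law, $(r,p)$ has law $\nu_N(\cdot|\Omega_0)$, and $\zeta$ is independent with density proportional to $e^{-U}$. The maximizer is $U'(\zeta)$, and
\[
U(\zeta+v)\le U(\zeta)+v\cdot U'(\zeta)+\tfrac12v\cdot\Sigma^{-1}v .
\]
Integrating $e^{-U(\zeta+v)}$ shows that the mean of $e^{-v\cdot U'}$ is at most $e^{v\cdot\Sigma^{-1}v/2}$. So the event that the maximizer is interior to $\mc K$ is overwhelming for both laws. On this event $U=\frac12\zeta\cdot\Sigma^{-1}\zeta$. Thus the two joint laws are $O(N^{-s})$ apart in total variation for every $s$. The same is then true of the conditional laws given $\xi$, on an overwhelming event. Under both laws $\zeta$ is log-concave, so its moments are bounded by powers of $N$. It therefore suffices to prove the lemma for the modified law.

For $h\in\mc K$, the Hessian of $\Xi(h)$ on $\Omega_0$ is at most $N^{C\eta}K^{3/2}\le1/4$, by tameness. So $\mc H+U(\xi-\Xi)$ is a maximum of functions with Hessian at least $1/4$. Where the maximizer is interior, its Hessian is at least $\frac14+\partial\Xi^*\,\Sigma^{-1}\partial\Xi$. The Brascamp-Lieb inequality \cite{bl} bounds a variance by the mean of $\partial f\cdot(\text{Hessian})^{-1}\partial f$. Up to a negligible term, it gives
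\[
\Var(f|\xi)\le C\,\E\big[|\alpha|^2+|\Sigma^{1/2}h|^2\,\big|\,\xi\big]\qquad\text{if }\partial f=\alpha+(\partial\Xi)(h).
\]
For $f=w$, use \eqref{dw} with $h=(\omega^{-1}P\mb Z,P\mb P,P\bT)$ and
\[
\alpha=(1-P)\mb Z\cdot dq+(1-P)\mb P\cdot dp+(1-P)\bT\cdot de-(\partial\mc C)(\nabla P\mb P).
\]
On $\Omega_0$, both $|\alpha|$ and $|\Sigma^{1/2}h|$ are at most
\[
N^{C\eta}K^{-1}\big(|\mb Z|+|\nabla\mb P|+|\nabla\bT|+N^{-1}|\mb P|+N^{-1}|\bT|\big).
\]
This proves (i), and (ii) follows by the conditional Schwarz inequality.
\end{proof}

Taking $f(g)=\ms s\cdot\Sigma^{1/2}g$ and using \eqref{score}, we obtain
\begin{equation}\label{crude}
\|g_w\|+\|\omega\,\partial_{\xi^q}\bar w\|\preceq1 .
\end{equation}

\begin{lemma}\label{l:ibp}
If $\Phi$ is a main flow or $\Phi^0$, then
\[
\E[w'X^*\Phi(g)|\xi]=g\cdot\E[\Phi^*Xw|\xi]-g\cdot\E(\Phi^*\Phi^\Xi)\,g_w+O_2(K^{1/2}).
\]
\end{lemma}

\begin{proof}
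Apply \eqref{ibp} to $Y=\sum_a\Phi_a(g)X_a$. Then $(Y\Xi)(\ms s)=T(g,\nabla\ms s)$ with $T=\Phi^*\Phi^\Xi$. By \eqref{score}, $\E T$ gives the second term. The gradient of $(T-\E T)(g,\nabla\ms s)$ has the form required in Lemma \ref{l:bl}, with
\[
\alpha=(\partial T)(g,\nabla\ms s),\qquad h=-\Sigma^{-1}\nabla^*(T-\E T)^*g .
\]
Since $\ms s$ is independent of $(r,p)$ and $|\Sigma^{-1/2}\nabla^*|\le K$, Lemma \ref{l:flow} gives $|\alpha|+|\Sigma^{1/2}h|\preceq K^{3/2}$.
\end{proof}

Next we replace the energy by the kinetic energy. Let $\hat e(h)=e(h)-\ms k(\frac2d\mf ch)$. It is orthogonal to every $e(h')$.

\begin{lemma}\label{l:bg}
For slow $h$, $\E[w'\hat e(h)|\xi]=O_2(K^{-1/2})$. For deterministic $h$, $|\langle w,\hat e(h)\rangle|\preceq|h|$.
\end{lemma}

\begin{proof}
We have $\hat e(h)=\partial^*Y(h)$, where
\[
Y^r=\ms b(h),\qquad Y^p_x=-\tfrac1d\big((\mf c-\tfrac d2)h\big)_xp_x .
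\]
The multiplier $\mf c-\frac d2$ is tame, as its form is $\E\,\ms b(h)\cdot\partial\ms v(h')$. So $Y$ and the map $h\mapsto(Y(h)e_x)_x$ are tame and centred. By \eqref{dw},
\[
\langle w,\hat e(h)\rangle=\langle\mb Z,\mc I^*Y^r\rangle+\langle\mb P,Y^p\rangle+\langle\bT,Ye\rangle .
\]
The second claim follows from \eqref{ir}, \eqref{spec} and Proposition \ref{p:hypo}.

For the first, let $P'=P_{\sqrt K}$ and define
\[
Y_1=(1-P')Y,\qquad m_x=Y_1e_x,\qquad Y_2=Y_1-\sum_x(P'm)_x\Theta_x .
\]
Since $|P'YP'|\preceq K^{d/4}$ and $\E Ye=0$, we have $|P'\,\E m\,P'|\preceq K^{d/4}$. We apply Lemma \ref{l:conc}(ii) to $P'Y$, and to $P'm$ with $\ms q_x=\partial^*\Theta_x$ and $U=\Theta$. It shows that $\hat e-\partial^*Y_2$ has gradient $\preceq K^{3/4}$. By Lemma \ref{l:bl}, it contributes $O_2(K^{-1/4})$.

Now apply \eqref{ibp} to $Y_2$. By Proposition \ref{p:hypo},
\[
Y_2w=\mb Z\cdot\mc I^*Y_1^r+\mb P\cdot Y_1^p+\bT\cdot(1-P')m=O_2(K^{-1/2}).
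\]
The field $Y_1$ annihilates the slow modes of $q$ and $p$. So on $\Omega$, whose complement has negligible probability,
\[
(Y_2\Xi)(\ms s)=(Y_2\mc C)(\nabla\ms s^p)+\sum_{x,y}(P'm)_x\big[(\ms s^e_x-\ms s^e_y)\Theta_xe_y+(\ms s^p_x-\ms s^p_y)\cdot\Theta_xp_y\big].
\]
The right side has the form $T(h,\nabla\ms s)$, with $|T|\preceq1$ and $KT$ tame. As in Lemma \ref{l:ibp}, Lemma \ref{l:bl} applies, now with $a=K$. This term contributes $O_2(1)$.
\end{proof}

Let $\Psi_Kw$ be the centred slow field with components $\Phi^*Xw-\E\Phi^*Xw$, where $\Phi$ runs over the main flows. Let
\[
\mf m(w)=\sup_{|g|\le1}|\langle w,p\cdot\nabla^*g\rangle|+\sup_{|g|\le1}|\langle w,\ms k(\nabla^*g)\rangle| .
\]
It is essential that the next estimate contains no factor $N^{C\eta}$.

\begin{proposition}\label{p:key}
Let $K$ be a cutoff and $N^{-1/2}\le\mu\le\lambda=K^3$. Let $u=G_\lambda j(g)$ and $w=G_\mu(j(g')+f_0)$, for sources with $g,g'$ slow. Then
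\begin{align*}
\lambda|\langle u,w\rangle|\le{}&C\sum_k\|\widehat{\Psi_Ku}(k)\|\,\|\widehat{\Psi_Kw}(k)\|\\
&+C\big(\mf m(u)+\mf m(w)+\lambda^{-1/2}\|f_0\|+K^{1/4}\big).
\end{align*}
\end{proposition}

\begin{proof}
We first identify $g_w=(g_w^p,g_w^e)$. Test $\Sigma\partial_\xi\bar w=\E[w'\Xi|\xi]$ with $h^p$ or $h^e$ of the form $\nabla^*\phi$. The term $\mc C(\nabla\nabla^*\phi)$ contributes $O_2(K)$ by Lemma \ref{l:bl}. The term $\hat e(\nabla^*\phi)$ contributes $O_2(K^{1/2})$ by Lemma \ref{l:bg}. To what remains we apply Lemma \ref{l:ibp}, noting that
\[
\langle X^*\Phi^p(\phi),\Xi(h)\rangle=\phi\cdot\nabla h^p,\qquad\langle X^*\Phi^{\ms k}(\phi),\Xi(h)\rangle=\tfrac d2\,\phi\cdot\nabla h^e .
\]
The result is
\begin{equation}\label{gw}
\begin{split}
(\Sigma+1)g_w^p&=\E[\Phi^{p*}Xw|\xi]+O_2(K^{1/2}),\\
(\Sigma+\mf c)g_w^e&=\tfrac2d\,\mf c\,\E[\Phi^{\ms k*}Xw|\xi]+O_2(K^{1/2}).
\end{split}
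\end{equation}
The same holds for $u$. In particular $|\E g_w|\le C\mf m(w)+K^{1/4}$.

We have $\langle u,w\rangle=\langle\bar u,\bar w\rangle+\langle u',w'\rangle$, and $\lambda|\langle u',w'\rangle|\preceq K$ by Lemma \ref{l:bl}. Up to a negligible error, the two resolvent equations give
\[
(\lambda+\mu)\langle\bar u,\bar w\rangle=\langle j(g)+Lu,\bar w\rangle+\langle j(g')+f_0+Lw,\bar u\rangle .
\]
By \eqref{energy}, $|\langle f_0,\bar u\rangle|\le C\lambda^{-1/2}\|f_0\|$. Since $X\bar w=\Phi^\Xi(g_w)$,
\[
\langle\gamma Su,\bar w\rangle=-\big\langle g_w,\E[\Phi^{\Xi*}Xu|\xi]\big\rangle .
\]
By \eqref{jlow}, \eqref{crude} and Lemma \ref{l:flow}(iii),
\[
|\langle j(g),\bar w\rangle|\le|g\cdot\E(\Phi^{j*}\Phi^\Xi)\,\E g_w|+K^{1/4}\le C\mf m(w)+CK^{1/4}.
\]

For the Hamiltonian part we let $\zeta$ follow the sound waves. The operator $A_0$ is antisymmetric and commutes with $\Sigma$. So $\tilde A=A+(A_0^*\zeta)\cdot\partial_\zeta$ is antisymmetric for the joint law, and $\tilde A\xi=A_0^*\xi+\mc J$ by \eqref{slow}. We have $\E\tilde A(\bar u\bar w)=0$, and $u',w'$ are orthogonal to functions of $\xi$. Therefore
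\[
\langle Au,\bar w\rangle+\langle Aw,\bar u\rangle=-\langle u',\mc J(\partial_\xi\bar w)\rangle-\langle w',\mc J(\partial_\xi\bar u)\rangle .
\]
The terms $\ms r$ and $\Phi^0$ of $\mc J$ contribute $\preceq K^{1/2}$, by Lemmas \ref{l:bl} and \ref{l:ibp}, \eqref{crude} and $|\Phi^0|\preceq K^{1/2}$. Up to such an error, Lemma \ref{l:ibp} gives
\[
\langle u',\mc J(\partial_\xi\bar w)\rangle=\big\langle g_w,\ \E[\Phi^{\mc J*}Xu|\xi]-\E(\Phi^{\mc J*}\Phi^\Xi)g_u\big\rangle .
\]

By \eqref{gw}, every term still to be bounded has the form $\langle g_w,\ms M\,\E[\Phi^*Xu|\xi]\rangle$, possibly with $u$ and $w$ exchanged. Here $\Phi$ is a main flow and $\ms M$ is a multiplier of norm at most $C$. The product of the means is at most $C|\E g_w|$. Expand the product of the centred parts in Fourier series and use \eqref{gw} again. Conditional expectation contracts each Fourier coefficient, which gives the sum in the statement.
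\end{proof}

\section{Green-Kubo formula}\label{s:gk}

\begin{lemma}\label{l:psi}
There is $M=M(d)\ge2$ such that, for cutoffs $K'\le K$ and for $w,\tilde w$ as in Proposition \ref{p:hypo}:

{\rm(i)} $\|\Psi_Kw-\Psi_K\tilde w\|\le C\mc D(w-\tilde w)^{1/2}+K$;

{\rm(ii)} $\|P_{K'}\Psi_Kw-\Psi_{K'}w\|\le K^{1/4}$;

{\rm(iii)} if $u=G_\lambda j(g)$ with $\lambda=K^3$, $|g|\le1$, and $K'\le K^M$, then $\|P_{K'}\Psi_Ku\|\le K^{1/4}$.
\end{lemma}

\begin{proof}
Parts (i) and (ii) follow from Lemma \ref{l:flow}(iii) and (iv).

For (iii), let $\ell=\lambda^{-1}\log^2N$. Let $\mc F_a$ be generated by $(r,p)$ in the cube of radius $3\ell$ around the bond of $a$, and let $\phi_a=\E[X_au|\mc F_a]$. By Lemma \ref{l:cone}, $u$ is the sum of an $\mc F_a$-measurable function, a function invariant under $X_a$, and a negligible term $u_a$. Since $X_a$ commutes with $\E[\cdot|\mc F_a]$, we get $\|X_au-\phi_a\|^2\le\|u_a\|\,\|X_a^2u\|$, which is negligible.

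For $x$ in the cube,
\[
\partial'_x\phi_a=\E[\partial'_xX_au|\mc F_a]-\Cov(X_au,\partial'_x\mc H|\mc F_a),
\]
and $\Var(\partial'_x\mc H|\mc F_a)\le C$. So $\|\partial'\phi\|\preceq\lambda^{-1}$. Let $g'$ be a plane wave. Since $\phi_a$ is local and $K\Phi$ is tame, on $\Omega_0$ we have
\[
|\partial(\Phi(g')\cdot\phi)|\le N^{C\eta}K^{-1}\ell^C\,|g'|_\infty\big(|\phi|+|\partial'\phi|\big).
\]
The Poincar\'e inequality on $\Omega_0$ gives $\Var(\Phi(g')\cdot Xu)\le K^{-C}N^{-d}$. The complement of $\Omega_0$ is negligible here, by the $L^4$ bound on $Xu$. Now sum over the $O((K'N)^d)$ modes of $P_{K'}$.
\end{proof}

Let $\kappa_\lambda=\int_0^\infty e^{-\lambda t}C_j(t)dt$.

\begin{lemma}\label{l:lim}
For $0<\mu\le\lambda\le1$ there is a number $\mf d(\lambda,\mu)\ge0$ with the following property. If $\mu\ge N^{-1/2}$ and $g$ is a plane wave with wave numbers $\pm k$, then
\[
\big|\mc D\big((G_\lambda-G_\mu)j(g)\big)-\mf d(\lambda,\mu)^2\big|+\big|\langle j(g),G_\mu j(g)\rangle-\kappa_\mu\big|
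\]
is at most $C_\eta\,\mu^{-C}(N^{-1/4}+|k|\log^CN)$.
\end{lemma}

\begin{proof}
Both quadratic forms in $g$ are convolutions, with kernels bounded by $C$. Let $\ell=\mu^{-1}\log^2N$, and let $w$ be $G_\lambda j_b$ or $G_\mu j_b$. By Lemma \ref{l:cone}, $w$ differs negligibly from a function $w_{\rm loc}$ of range $\ell$. For distant $a$, $\|X_aw\|^2=-\langle w-w_{\rm loc},X_a^2w\rangle$ is negligible. For distant $b'$, $\langle j_{b'},w_{\rm loc}\rangle=0$, since the momenta are independent and centred. So the kernels are negligible beyond distance $3\ell$.

Since $\mc D(w)=-\langle w,Lw\rangle$ and $LG_\mu=\mu G_\mu-1$, each entry is a combination of scalar products of the functions $j_b$, $G_\lambda j_b$, $G_\mu j_b$. By Lemmas \ref{l:cone} and \ref{l:tv}, it changes by at most $C\ell^CN^{-1/2}$ when $N$ is replaced by $N'\in[N,2N]$. Summing over dyadic $N$ shows that the symbols at $k=0$ converge at the stated rate. They are scalar by the symmetries of the lattice. The symbols at $k$ differ from them by $O(\ell^{d+1}|k|)$ plus a negligible term.
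\end{proof}

The function $\mf d$ is bounded and satisfies the triangle inequality. By \eqref{h-1}, $|\kappa_\lambda-\kappa_\mu|\le C\mf d(\lambda,\mu)$.

\begin{proposition}\label{p:cauchy}
If $\eta$ is small enough, then $\sup_{\mu\le\lambda}\mf d(\lambda,\mu)\to0$ as $\lambda\to0$.
\end{proposition}

\begin{proof}
Let $g$ be a constant field of norm one, $u_\lambda=G_\lambda j(g)$ and $w=u_\mu$. By translation invariance $\mf m(u_\lambda)=\mf m(w)=0$. Let $K$ and $K'=K^M$ be cutoffs, and let $N^{-1/2}\le\mu\le\lambda=K^3$. Set
\[
a(K)=\|\Psi_Kw\|^2,\qquad b(K)=\mc D(w-u_\lambda),\qquad s=\|(1-P_{K'})\Psi_Kw\| .
\]
These quantities are at most $C$. Since $(\mu-L)(w-u_\lambda)=(\lambda-\mu)u_\lambda$, we have $b(K)\le\lambda|\langle u_\lambda,w\rangle|$. Apply Proposition \ref{p:key}, and split the sum at $K'$. By Lemma \ref{l:psi}(i) and (iii),
\[
b(K)\le C\big(s+b(K)^{1/2}\big)s+CK^{1/4},\qquad\text{so}\qquad b(K)\le Cs^2+CK^{1/4}.
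\]
By Lemma \ref{l:psi}, $s^2\le a(K)-a(K')+CK^{1/4}$ and $a(K')\le Cb(K)+CK^{1/4}$. Together these give $a(K')\le C(a(K)-a(K'))+CK^{1/4}$, that is,
\[
a(K^M)\le\theta\,a(K)+CK^{1/4},
\]
with $\theta<1$ \emph{independent of $\eta$}. We iterate, passing from $b$ to $a$ at the start and from $a$ to $b$ at the end:
\[
b(K^{M^i})\le C\theta^{i-1}b(K)+CK^{1/4}.
\]
This holds provided $K$ and $K^{M^i}$ are cutoffs and $\mu\le\lambda^{M^i}$. Fix $i$ with $C\theta^{i-1}\le1/16$, and let $B=M^i$.

Given a small $\lambda$ and $\mu\in[\lambda^{B^2},\lambda^B]$, take $N=\lceil\lambda^{-C_1B^2}\rceil$. Here $C_1\ge2$ is so large that the error in Lemma \ref{l:lim} is at most $\lambda$. We now require $\sqrt\eta<1/(4C_1B^2)$. Then $K=\lambda^{1/3}$ and $K^B$ are cutoffs, and
\[
\mf d(\lambda^B,\mu)\le\tfrac14\mf d(\lambda,\mu)+C\lambda^{1/24}.
\]
By the triangle inequality, $\mf d(\lambda^B,\mu)\le\frac13\mf d(\lambda,\lambda^B)+C\lambda^{1/24}$. Let $\lambda_l=2^{-B^l}$, and let $\mf d_l$ be the supremum of $\mf d(\lambda_l,\mu)$ over $\mu\in[\lambda_{l+1},\lambda_l]$. For large $l$ we have $\mf d_{l+1}\le\mf d_l/3+C\lambda_l^{1/24}$. So $\sum_l\mf d_l<\infty$, which proves the claim.
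\end{proof}

Hence $\kappa_0=\lim_{\lambda\to0}\kappa_\lambda$ exists in $[0,\infty)$. We record one more consequence. Let $\lambda\to0$, and let $N$ and the plane wave $g$ vary in such a way that $K=\lambda^{1/3}$ and $K^{1/M}$ are cutoffs and $\lambda^{-C}(N^{-1/4}+|k|\log^CN)\to0$. Applying Lemma \ref{l:psi} to these two cutoffs, and then Lemma \ref{l:lim}, we get
\begin{equation}\label{small}
\|\Psi_KG_\lambda j(g)\|\le C\mf d(\lambda^{1/M},\lambda)+o(1)\longrightarrow0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $\lambda=1/t$ and $N=\lceil t^{C_2}\rceil$, with $C_2$ large and then $\eta$ small. Let $u=G_\lambda j(g)$, with $g$ constant of norm one. Proposition \ref{p:key} with $w=u$, and \eqref{small}, give $\lambda\|u\|^2\to0$. So $\mc D(u)=\langle j(g),u\rangle-\lambda\|u\|^2\to\kappa_0$. Since $j(g)=\lambda u-Lu$, the integral $\int_0^tj(g)(s)ds$ is a martingale of variance $2t\mc D(u)$ plus a term of norm at most $3\|u\|=o(\sqrt t)$. So its variance divided by $2t$ tends to $\kappa_0$. By Appendix \ref{app}, this ratio differs from $\int_0^t(1-s/t)C_j(s)ds$ by $o(1)$. Thus $\kappa=\gamma d+\kappa_0$.
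\end{proof}

\section{Energy diffusion}\label{s:end}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Since $\mf c\le C$, we may assume that $F$ and $H$ are smooth. By Appendix \ref{app}, we may compute $\sigma_{\ve,t}$ on the torus of side $N=\lceil\ve^{-C_3}\rceil$, with $C_3$ large. Let $h_x=\sqrt2N^{-d/2}\cos(k\cdot x)$. By Plancherel's formula and reflection symmetry, it suffices to prove that
\begin{equation}\label{goal}
\big\langle e(h),e^{\ve^{-2}tL}e(h)\big\rangle-c_v\,e^{-Dt|k|^2/\ve^2}\longrightarrow0
\end{equation}
whenever $|k|/\ve$ stays in a compact subset of $(0,\infty)$.

Define $\mu\sim|k|^2$ by $-\Delta h=\mu h$, and let $g=\nabla h/\sqrt\mu$. Set
\[
v=\mu G_\mu e(h),\qquad\alpha=\tfrac2d\langle v,\ms k(h)\rangle,\qquad w=\mu^{-1/2}\big(v-\alpha e(h)\big).
\]
Then $|\alpha|\le C$ and $\langle w,\ms k(h)\rangle=0$. By translations, reflections and the symmetry $(r,p)\to-(r,p)$, it follows that $\mf m(w)=0$. By \eqref{cons},
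\begin{equation}\label{weq}
(\mu-L)w=\alpha j(g)+f_0,\qquad f_0=\sqrt\mu\big((1-\alpha)e(h)-2\gamma\alpha\,\ms k(h)\big).
\end{equation}
The right side is a source. By Lemma \ref{l:bg}, $|\langle w,e(h)\rangle|=|\langle w,\hat e(h)\rangle|\preceq1$. So $\langle f_0,w\rangle\to0$ if $\eta$ is small.

Let $K=\ve^{c_1}$, $\lambda=K^3$ and $u=G_\lambda j(g)$. We take $c_1$ small, and then $\eta$ small, so that \eqref{small} applies. This is the last condition on $\eta$. The quantities $\mf m(u)$, $\lambda^{-1/2}\|f_0\|$ and $\langle f_0,u\rangle$ are $O(\ve\lambda^{-1/2})=o(1)$. So Proposition \ref{p:key} gives $\lambda\langle u,w\rangle\to0$. The function $z=w-\alpha u$ solves $(\mu-L)z=f_0+\alpha(\lambda-\mu)u$. Therefore
\[
\mu\|z\|^2+\mc D(z)\le\langle f_0,z\rangle+C\lambda|\langle u,w\rangle|\longrightarrow0 .
\]
It follows that $\|v-\alpha e(h)\|=\sqrt\mu\|w\|\to0$. By \eqref{h-1} and Lemma \ref{l:lim}, also $\langle j(g),w\rangle=\alpha\kappa_0+o(1)$.

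Now take the scalar product of \eqref{weq} with $e(h)/\sqrt\mu$:
\[
\sqrt\mu\,\langle w,e(h)\rangle+\langle w,j(g)\rangle=(1-\alpha)\mf c(k)-\gamma d\,\alpha .
\]
By Lemma \ref{l:cv}, $\mf c(k)\to c_v$. So $\alpha\kappa=(1-\alpha)c_v+o(1)$, that is, $\alpha\to1/(1+D)$. Since $Lv=\mu(v-e(h))$, we obtain $\|Lv+D\mu v\|=o(\mu)$. By Duhamel's formula,
\[
\big\|e^{\ve^{-2}tL}v-e^{-D\mu t/\ve^2}v\big\|\longrightarrow0 .
\]
As $\|v-\alpha e(h)\|\to0$ and $\|e(h)\|^2\to c_v$, this proves \eqref{goal}.
\end{proof}

\appendix
\section{The thermodynamic limit}\label{app}

\begin{lemma}\label{l:cone}
Let $f$ be $e_x$ or $j_b$, and let $\ell\le N/4$. There is a function $f_{t,\ell}$ of $(r,p)$ in the cube of radius $\ell$ around $x$ or $b$, independent of $N$, such that $\|e^{tL}f-f_{t,\ell}\|_{L^4}\le Ce^{Ct-c\ell}$. In particular, for $N^{-1/2}\le\mu\le1$, $G_\mu f$ differs negligibly from a function of range $\mu^{-1}\log^2N$.
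\end{lemma}

\begin{proof}
The stochastic equations for $(r,p)$ have Lipschitz coefficients of finite range. Compare their solution with that of the cube with free boundary, using the same initial data and Brownian motions. All coordinates of both have eighth moments at most $Ce^{Ct}$. Let $a_y(t)$ be the eighth moment of their difference at $y$. It\^o's formula and Gronwall's inequality give $\sum_ye^{-|y-x|}a_y(t)\le Ce^{Ct-\ell/2}$, the sum being over the cube. Let $f_{t,\ell}$ be the expectation of $f$ at time $t$ for the dynamics of the cube. For the last claim, use this bound for $t\le c\ell/2C$ and stationarity for larger $t$.
\end{proof}

\begin{lemma}\label{l:tv}
For $N\le N'\le2N$, the laws of $(r,p)$ in a cube of radius $\ell$ under $\nu_N$ and $\nu_{N'}$ differ by at most $C\ell^C/N$ in total variation.
\end{lemma}

\begin{proof}
We may assume $\ell\le N/20$. We use the coupling of \cite{fs}. Run $dq=-\partial_q\mc H\,dt+\sqrt2\,dB$ on both tori, from equilibrium with zero spatial mean, and with the same $B$ on $[0,N)^d$. By \eqref{ir}, $\E|q_x(t)|^2\le C$ for $t\le N^2$. Inside the cube, the difference $\phi$ of the two solutions solves $\dot\phi=-\nabla^*a\nabla\phi$, with $1/2\le a\le3/2$. Testing with $\phi$ times the square of a cutoff function gives
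\[
\int_0^{N^2}\sum_b\E|\nabla_b\phi|^2\,dt\le CN^d,
\]
the sum being over the middle half of the cube. So at some time and in some cube of radius $\ell+1$, $\sum_b\E|\nabla_b\phi|^2\le C\ell^dN^{-2}$. Modulo a constant, the boundary values of the two solutions on this cube then differ by at most $C\ell^C/N$ in mean.

The law of the interior given the boundary values is the same kernel on both tori. This kernel is Lipschitz from $\ell^2$ to total variation. Indeed, by the Poincar\'e inequality, the derivative of its log-density in a unit direction has variance at most $C$. Translation invariance concludes the proof.
\end{proof}

By these two lemmas, the correlations of $e$ and of $j$ at distance $|x|$ and time $t$ converge as $N\to\infty$, with an error $O((1+|x|+t)^CN^{-1/4})$. Since $j_b$ is orthogonal to functions of distant variables, the correlations of $j$ are bounded by $C\min(1,e^{Ct-c|x|})$.

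\begin{lemma}\label{l:cv}
The limit $c_v$ exists, and $|\mf c(k)-c_v|\preceq|k|+N^{-c}$.
\end{lemma}

\begin{proof}
Let $\bar h_b=(h_x+h_y)/2$. The vector field $\ms b(h)$ is the gradient of $(\partial^*\partial)^{-1}\ms v(h)$, so it solves
\[
(\partial^*\partial+1+\delta\mc R\psi'')\,\ms b(h)=\mc R(\bar hV').
\]
The operator on the left has an inverse of norm at most $2$ on $L^2(\nu_N;\ell^2)$. Let $h_x=e^{ik\cdot x}$, extended to bonds by $h_{(x,y)}=h_x$, and let $m=V'-\delta\psi''\ms b(1)$. Then $\ms b(h)-h\ms b(1)$ solves the same equation with right side
\[
\mc R(hm)-h\mc Rm+\mc R\big((\bar h-h)V'\big).
\]
By \eqref{spec}, $\|\hat m(k')\|\preceq1$. The symbol of $\mc R$ changes by at most $C|k|/|k'|$ between $k'$ and $k'+k$. So by \eqref{ir} the right side has norm $\preceq N^{d/2}|k|$. Since $\mf c(k)-d/2$ is $N^{-d}$ times the Hermitian product of $\ms b(h)$ and $\bar hV'$, we get $|\mf c(k)-\mf c(0)|\preceq|k|$.

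Now let $h$ be a smooth bump of norm one and width $\ell=N^c$, with $c$ small. Then $|\|e(h)\|^2-\mf c(0)|\preceq1/\ell$. By Lemma \ref{l:tv}, $\|e(h)\|^2$ changes by at most $C\ell^CN^{-1/2}$ between $N$ and $N'\in[N,2N]$. So $\mf c(0)=N^{-d}\Var\mc H$ converges at a polynomial rate.
\end{proof}

\end{document}
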